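# Space-time Bounds and Global Well-posedness at Zero Regularity for the Periodic Quintic NLS in 1D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quintic nonlinear Schrödinger equation on the circle at the critical regularity $s=0$. The mass is arbitrary in the defocusing case and lies below that of the ground state in the focusing case. We prove global well-posedness for all data with $\sum_k|\hat u_0(k)|^2\log^{1/2}(2+1/|\hat u_0(k)|)<\infty$, a condition which ignores the location of the frequencies. We also prove that, for every function in $L^2$, almost every change of signs of its Fourier coefficients gives a datum with a unique global solution, stable under all $L^2$ perturbations. Both results rest on an $L^p_{t,x}$ bound, $p<6$, which depends only on the mass.

## 1. Introduction

This paper concerns the Cauchy problem
$$i\partial_tu+\partial_x^2u=\mu|u|^4u,\qquad u(0)=u_0\in L^2(\mathbb T),\tag{NLS}$$
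where $\mathbb T=\mathbb R/2\pi\mathbb Z$, and $\mu=1$ (defocusing) or $\mu=-1$ (focusing). A *solution* on a compact interval $I$ is a distributional solution in $C(I;L^2)\cap L^6(I\times\mathbb T)$. Solutions conserve the mass $\|u(t)\|_2$, as one sees by differentiating the mass of a frequency truncation. Scaling also preserves the mass, so $L^2$ is the critical space.

Call $M<\infty$ *admissible* if $\mu=1$, or if $\mu=-1$ and $M<\|Q\|_{L^2(\mathbb R)}$, where $Q$ is the ground state on the line. Our first result is a nonlinear Strichartz estimate.

**Theorem 1.1.** *If $M$ is admissible, every solution on $I$ of mass at most $M$ satisfies*
$$\int_{I\times\mathbb T}|u|^p\le C_M\Big(1+\frac{|I|}{6-p}\Big),\qquad 2\le p<6 .$$

For $\alpha>0$ let
$$\mathcal E^\alpha=\Big\{f\in L^2(\mathbb T):\ \sum_k|\hat f(k)|^2\log^{2\alpha}\big(2+1/|\hat f(k)|\big)<\infty\Big\}.$$
Its Banach norm, and the solution space $Y^\alpha$, are defined in §5.2. Each $\mathcal E^\alpha$ contains every $H^s$ with $s>0$, and every $f$ with $\hat f\in\ell^p$ for some $p<2$. Membership of $\mathcal E^{1/2}$ means that $|\hat f|^2$ has finite Shannon entropy. These spaces are invariant under all permutations of the frequencies, so they impose no smoothness, not even logarithmic.

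**Theorem 1.2.** *Let $\alpha\ge1/4$ and let $u_0\in\mathcal E^\alpha$ have admissible mass. Then (NLS) has a global solution $u\in C(\mathbb R;\mathcal E^\alpha)$, unique among solutions locally in $Y^\alpha$. For each $T$, the solution map is Lipschitz from a neighborhood of $u_0$ in $\mathcal E^\alpha$ to $C([-T,T];\mathcal E^\alpha)$.*

The next theorem assumes nothing about the moduli of the Fourier coefficients beyond square summability. Write $\phi^\omega=\sum_k\omega_k\hat\phi(k)e^{ikx}$, where the $\omega_k$ are independent uniform signs.

**Theorem 1.3.** *Let $\phi\in L^2(\mathbb T)$ have admissible mass. For almost every $\omega$, (NLS) has a global solution $u$ with $u(0)=\phi^\omega$. Every solution $u'$ on an interval $0\in I\subset[-T,T]$, of mass at most an admissible $M$, satisfies*
$$\sup_{t\in I}\|u'(t)-u(t)\|_2\le C(u,T,M)\,\|u'(0)-u(0)\|_2 .\tag{1.1}$$
*The solutions of Theorem 1.2 also satisfy (1.1) when $\alpha>1$.*

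In particular $u$ is unique, and it is the limit of the smooth solutions along any $L^2$ approximation of its datum. We do not prove well-posedness for *every* datum in $L^2$.

### 1.1. Context and previous work

Bourgain [B1] proved local well-posedness in $H^s$ for $s>0$. Christ, Colliander and Tao conjectured global well-posedness for all $s\ge0$; see [XYZ, §1]. For small mass, Skouloudis and Yu [SY] reached every $s>0$ by combining the $I$-method with a lossless $L^6$ estimate on times $(\log N)^{-C}$. For large defocusing data, Dodson [D3] obtained $s>1/3$.

The sharp $L^6$ estimate over a period was found by Deng–Fan–Guo–Guo–Luo [DFGGL], together with a lossless weak-type estimate, and independently by Li–Yung [LY]. Xu, Yang and Zhang [XYZ] then proved the sharp short-time estimate and an inverse theorem. They deduced global well-posedness for all $s>0$ and all admissible masses, as Herr and Kwak [HK1, HK2] had done on $\mathbb T^2$. This is the strongest earlier result known to us. The focusing threshold cannot be included, by an example of Ogawa and Tsutsumi (see [XYZ]).

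Positive regularity is essential to those iterations. A constant factor is lost in time $1/\log N$, and it is recovered by replacing $N$ by $KN$, which gains $K^{-s}$. No such gain is available for our data. Moreover, the flow is not uniformly continuous in $L^2$ [DFGGL, §1].

The exponent $1/4$ is the limit of the iteration method. By Bourgain's lower bound [B1], for each $T>0$ some free translate $f$ of $N^{-1/2}\sum_{k=1}^Ne^{ikx}$ has $\int_{[0,T]\times\mathbb T}|e^{it\partial_x^2}f|^6\gtrsim_T\log N$. Its quintic Picard iterate therefore has $\mathcal E^\alpha$ norm $\gtrsim_T(\log N)^{1+\alpha}$, whereas $\|f\|_{\mathcal E^\alpha}^5\sim(\log N)^{5\alpha}$. Compare Kishimoto [K] for $\alpha=0$.

### 1.2. Proof outline

We order the Fourier modes by size. Any $n$ modes evolve almost freely on $O(\log n)$ time intervals. The remaining modes have small coefficients, so their large values are evenly distributed in time, and conservation of mass controls them. Theorem 1.1 then reduces to counting Euclidean bubbles.

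Next we bound the flux of mass towards high frequencies. Frequencies whose values of $\log\log|k|$ differ by $h$ interact at rate roughly $1/h$, so mass cannot reach infinity in finite time. Near a putative blow-up time the solution is thus a large low-frequency part plus a small tail. The low frequencies cannot spread the tail over many new modes, because large squares are far apart. The same holds in the presence of a random free wave, and this rules out blow-up.

### 1.3. Organization of the paper

Section 2 sets up the function spaces, and §3 proves Theorem 1.1. Section 4 treats separated frequencies, and §5 proves Theorems 1.2 and 1.3. Appendix A proves a linear level set estimate.

### 1.4. Notation

Put $S(t)=e^{it\partial_x^2}$, $\mathcal L=i\partial_t+\partial_x^2$ and $\mathcal N(u)=|u|^4u$. We write $Sf$ for the free wave, $P_E$ for the projection to the frequencies in $E$, and $\langle f\rangle$ for the spatial mean. The *spectrum* is the spatial Fourier support. Time intervals are compact and have length at most $1$, unless stated otherwise. For functions of $(t,x)$, $\int_I$ and $L^p(I)$ refer to $I\times\mathbb T$. Finally,
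$$\Xi_\lambda(\zeta)=|\zeta|^2\min(|\zeta|,\lambda)^4 .$$

## 2. Function Spaces and Preliminary Lemmas

### 2.1. Free waves

We quote three results. By [DFGGL, Theorem 1.1],
$$\|Sf\|_{L^{6,\infty}(\mathbb T^2)}\lesssim\|f\|_2 .\tag{2.1}$$
By [XYZ, Theorem 1.2], if $f$ has at most $n\ge2$ modes, then
$$\|Sf\|_{L^6(I)}\lesssim(1+|I|\log n)^{1/6}\|f\|_2 .\tag{2.2}$$
The same theorem gives, for each $c>0$, a $\beta>0$ with the following property. If also $\|f\|_2\le1$, $|I|\log n\le\beta$ and $\|Sf\|_{L^6(I)}\ge c$, then
$$|S(t_0)P_Af(x_0)|\ge\beta N^{1/2}\tag{2.3}$$
for some $(t_0,x_0)\in I\times\mathbb T$ and some interval $A$ of $N$ integers.

We need the following localization of (2.1), proved in Appendix A.

**Proposition 2.1.** *If $\|f\|_2\le b$ and $|\hat f|\le\eta$, then for all $\lambda>0$,*
$$\lambda^6\,|\{(t,x)\in I\times\mathbb T:|Sf|>\lambda\}|\lesssim|I|b^6+(\lambda\eta)^{1/2}b^5 .$$

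Integrating over the levels gives, for $\|f\|_2\le1$ and $\lambda\ge2$,
$$\int_I\Xi_\lambda(Sf)\lesssim|I|\,\|f\|_2^2\log\lambda+(\lambda\eta)^{1/2}.\tag{2.4}$$

**Lemma 2.2.** *For each $c>0$ there is $\beta>0$ with the following property. If $\|f\|_2\le1$, $\lambda\ge2$, $|I|\log\lambda\le\beta$ and $\|\min(|Sf|,\lambda)\|_{L^6(I)}\ge c$, then (2.3) holds with $\beta|I|^{-1/2}\le N\le\lambda^2/\beta$.*

*Proof.* Let $f_\kappa$ retain the coefficients with $(\kappa\lambda)^{-1}\le|\hat f|\le\kappa|I|^{1/4}$. The larger coefficients have $\ell^1$ norm at most $\kappa^{-1}|I|^{-1/4}$, and the smaller ones are handled by (2.4). Hence $\|Sf_\kappa\|_{L^6(I)}\ge c/2$ for large $\kappa$ and small $\beta$.

Let $\beta_0$ correspond to $c/2$ in (2.3). By pigeonholing, choose such a $\kappa$ with $8\beta_0^{-2}\le\kappa\le C(c)$ and $\|f_{\kappa^2}-f_\kappa\|_2\le\beta_0/4$. For small $\beta$ we get
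$$\beta_0N^{1/2}\le|S(t_0)P_Af_\kappa(x_0)|\le\min(\kappa\lambda,\ \kappa N|I|^{1/4}).$$
This gives the bounds on $N$. It also shows that $f-f_{\kappa^2}$ contributes at most $\kappa^{-2}(|I|^{-1/4}+N/\lambda)\le\beta_0N^{1/2}/4$ to (2.3). ∎

### 2.2. The spaces

Let $\|\varphi\|_{V^2(I)}$ be the supremum of $|\varphi|$ plus its $2$-variation. This is an algebra norm. After extension by zero, also for Banach-valued $\varphi$,
$$\|\varphi(\cdot+s)-\varphi\|_{L^2}\lesssim|s|^{1/2}\|\varphi\|_{V^2}.\tag{2.5}$$
For $w\in C(I;L^2)$ put
$$a_k(w)=\|e^{ik^2t}\hat w(t,k)\|_{V^2(I)},\qquad\|w\|_{Y(I)}=\|a_k(w)\|_{\ell^2}.$$
We *rank* the modes by decreasing $a_k(w)$. The following facts are standard; see [HHK, HTT].

* **(Y1)** $Y\subset V^2_S\subset U^q_S$ for $q>2$. Thus linear and bilinear $L^q$ estimates for free waves transfer to $Y$. Linear $L^6$ estimates transfer even to $V^4_S$.
* **(Y2)** For finitely supported $b_k\ge0$ and $t_0\in I$,
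$$\sum_k b_ka_k(w)\lesssim\sum_k b_k|\hat w(t_0,k)|+\sup\Big\{\Big|\int_I\mathcal Lw\,\bar g\Big|:a_k(g)\le b_k\Big\}.$$
* **(Y3)** Given a partition of $I$, let $\tilde w$ be free on each cell and agree with $w$ at its left endpoint. For $\lceil1/\tau\rceil$ equal cells, $\|w-\tilde w\|_{L^2(I)}\lesssim\tau^{1/2}\|w\|_Y$. For $O(\epsilon^{-2})$ greedily chosen cells, $\|w-\tilde w\|_{V^4_S}\lesssim\epsilon^{1/2}\|w\|_Y$.

Suppose that $g$ has at most $n$ modes, $0<\delta\le1/2$ and $\delta\log n\le1$. Then (2.2), (Y1) and $|g|\le n^{1/2}\|g\|_Y$ give
$$\int_I|Gg|\lesssim(1+|I|\log n)^{1/6}\|G\|_{L^{(6-\delta)/5}(I)}\|g\|_Y.\tag{2.6}$$
If $\|w\|_{L^\infty L^2}\le1$ and $|\hat w|\le\eta\le1$, then for each integer $a\ne0$,
$$\int_I\big|\widehat{|w|^2}(t,a)\big|\,dt\lesssim(1+\|w\|_Y)\eta^{1/2}.\tag{2.7}$$
Indeed, for a free wave this coefficient has $L^2_t$ norm $O(\eta)$ over a period, and we apply (Y3) with $\tau=\eta$.

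**Definition 2.3.** Consider numbers $B\ge\|w\|_{L^\infty L^2}$.

* $\|w\|_{W(I)}$ is the infimum of those for which $\|P_Ew\|_{Y(I)}\le B(\log n)^3$ whenever $n\ge3$ and $|E|\le n$.
* $\|w\|_{X(I)}$ is the infimum of those for which, for each $n\ge3$, $I$ splits into at most $\log n$ intervals $J$ with $\sup_{|E|\le n}\|P_Ew\|_{Y(J)}\le B$.

We also use the grand Lebesgue norm
$$\|w\|_{Z(I)}=\sup_{0<\delta\le1/2}\delta^{1/6}\|w\|_{L^{6-\delta}(I)}.$$

Then $\|w\|_W\le\|w\|_X\lesssim\|w\|_Y$. None of these three increases under restriction in time, or under Fourier multipliers bounded by $1$. The mode of rank $n$ has $a_k\lesssim n^{-1/3}\|w\|_W$.

**Lemma 2.4.** *Let $c_0=10^{-4}$ and $\|w\|_{W(I)}\le1$. Let $w'$ consist of the modes of rank greater than $n$. For $2\le\lambda\le n^{c_0}$,*
$$\int_I\min(|w'|,\lambda)^6\lesssim|I|\log\lambda+n^{-c_0}.$$

*Proof.* We may take $n$ large. Put $n_0=n$ and $n_{j+1}=\lceil\exp(n_j^{1/1200})\rceil$. Let $w_j$ consist of the ranks in $(n_j,n_{j+1}]$, and let $m_j(t)=\langle|w_j(t)|^2\rangle$. Then $\|w_j\|_Y\lesssim n_j^{1/400}$ and $|\hat w_j|\lesssim n_j^{-1/3}$. By (Y3) with $\tau=n_j^{-1/100}$, and (2.4) on each cell,
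$$\int_I\Xi_\lambda(w_j)\lesssim\log\lambda\int_Im_j\,dt+\lambda^4n_j^{-1/200}.\tag{2.8}$$

It suffices to sum over $j$ in one residue class modulo $3$. Let $s_j$ be the sum of the terms preceding $w_j$ in that class, and let $\Theta(\zeta)=|\zeta|^6/(1+|\zeta/\lambda|^6)$. Taylor's formula gives
$$\Theta(s_j+w_j)\le\Theta(s_j)+\nabla\Theta(s_j)\cdot w_j+C(1+\Theta(s_j))|w_j|^2+C\,\Xi_\lambda(w_j).$$
Put
$$e_j(t)=|\langle\nabla\Theta(s_j)\cdot w_j\rangle|+|\langle\Theta(s_j)(|w_j|^2-m_j)\rangle|,$$
which vanishes for $j<3$.

For $j\ge3$, $s_j$ has at most $r=n_{j-2}$ modes, and $|s_j|\le r^{1/2}$. On this range, Jackson's theorem approximates $\Theta$ and $\nabla\Theta$ within $O(\lambda^6r^{-1/2})$ by polynomials of degree $O(r)$. Evaluated at $s_j$, these polynomials have spectrum in a fixed set of size at most $(2r+1)^{Cr}\le n_j^{1/800}$. By (2.7),
$$\int_Ie_j\,dt\lesssim\lambda^6\big(n_{j-2}^{-1/2}+n_j^{-1/800}\big).$$
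Now $q_j=1+\langle\Theta(s_j)\rangle$ satisfies $q_{j+3}\le(1+Cm_j)q_j+C\langle\Xi_\lambda(w_j)\rangle+Ce_j$, and $\sum_jm_j\le1$. Apply the discrete Gronwall inequality at each time, then (2.8) and Fatou's lemma. ∎

**Lemma 2.5.** *(a) $\|w\|_Z\lesssim\|w\|_X$.*

*(b) Let $|G|\le\prod_{j=1}^5|w_j|$ and $B=\prod_j\|w_j\|_Z$. For each $n\ge3$, $I$ splits into at most $\log n$ intervals $J$ such that $\int_J|Gg|\lesssim B\|g\|_{Y(J)}$ for all $g$ with at most $n$ modes. For such $g$,*
$$\int_I|Gg|\lesssim B\|g\|_X\log n.\tag{2.9}$$
*If $\mathcal Lw=P_EG$ for some $E\subset\mathbb Z$, then $\|w\|_X\lesssim\|w\|_{L^\infty L^2}+B$.*

*Proof.* (a) Let $\|w\|_X=1$ and $\lambda\ge2$. Apply (2.2) to the first $\lceil\lambda^{1/c_0}\rceil$ modes on $O(\log\lambda)$ intervals, and Lemma 2.4 to the rest. This gives $\int_I\min(|w|,\lambda)^6\lesssim\log\lambda$. Integrate against $\delta\lambda^{-1-\delta}d\lambda$.

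(b) Take $\delta=1/(2\log n)$ and $p=(6-\delta)/5$, so that $\int_I|G/B|^p\lesssim\log n$. Split $I$ so that $|J|\log n+\int_J|G/B|^p\lesssim1$, and use (2.6). A common refinement of partitions gives (2.9), and (Y2) gives the last assertion. ∎

**Lemma 2.6 (Local smoothing).** *If $\psi=\sum_{|a|\le N}\psi_a(t)e^{iax}$ and $w$ has spectrum in $|k|\ge2N$, then*
$$\Big|\int_I(\psi-\psi_0)|w|^2\Big|\lesssim|I|^{1/2}\sum_{a\ne0}|a|^{-1/2}\|\psi_a\|_{V^2}\sum_k|k|^{-1/2}a_k(w)^2.$$

*Proof.* By (2.5), $|\int_I\varphi e^{i\Omega t}dt|\lesssim|I|^{1/2}|\Omega|^{-1/2}\|\varphi\|_{V^2}$. Expand the integral and use $|(k+a)^2-k^2|\gtrsim|ak|$. ∎

## 3. Proof of Theorem 1.1

We use Dodson's theorems [D1, D2]: a solution on the line with mass at most an admissible $M$ is global, scatters, and has $L^6(\mathbb R^2)$ norm at most $C(M)$. Their use on tori follows [HK2, XYZ], and the extinction argument below goes back to [IP]. Constants in this section may depend on $M$.

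### 3.1. Reducing to short intervals

It suffices to consider $|I|\le1$ and $p\ge11/2$. If the theorem fails, there is a sequence of solutions and intervals for which the finite quantity
$$A=\sup_{0<\delta\le1/2}(1+|I|/\delta)^{-1}\int_I|u|^{6-\delta}$$
tends to infinity. We suppress the index and pass to subsequences freely. Choose $\delta$ attaining at least $A/2$, and put
$$m=\int_I|u|^{6-\delta},\qquad\nu(J)=\frac{A|J|}\delta+\sum_{j\ge0}4^{-j}\int_J|u|^{6-2^{-j}\delta}.$$
Then $m\to\infty$ and $\nu(I)\le6m$.

Cut $I$ into consecutive intervals with $\int_J|u|^{6-\delta}=1$, discarding a remainder, and fix a large integer $L$. Some union $I^*$ of $L$ consecutive intervals has $\nu(I^*)\le12L$. At least $L/2$ of its members are *good*, meaning that $\nu(J)\le24$. We shall bound their number independently of $L$, which is a contradiction.

If $J$ is good or $J=I^*$, then $|J|/\delta\to0$. Moreover, (Y2) and (2.6) give
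$$\|P_Eu\|_{Y(J)}\lesssim\nu(J)(2+\delta\log|E|)^3.\tag{3.1}$$
In particular $\|u\|_{W(J)}\lesssim\nu(J)$.

Let $J$ be good and $\lambda=e^{12/\delta}$. The set $\{|u|>\lambda\}$ contributes at most $96\lambda^{-\delta/2}<1/4$ to $\int_J|u|^{6-\delta}$, and $\{|u|\le1\}$ contributes $o(1)$. Thus $\int_J\min(|u|,\lambda)^6\ge1/2$.

Let $v$ consist of the first $\lceil e^{K/\delta}\rceil$ modes on $J$, where $K$ is a large constant. Lemma 2.4 and (3.1) give $\|\min(|v|,\lambda)\|_{L^6(J)}\ge1/2$ and $\|v\|_{Y(J)}\lesssim K^3$. By (Y3), (Y1) and (2.2), there is $J'=[t',t'']\subset J$ with
$$\|\min(|S(t-t')v(t')|,\lambda)\|_{L^6(J')}\gtrsim K^{-C}.$$
By (2.4), the same norm for $u(t')-v(t')$ is $O(e^{-cK})+o(1)$. Fixing $K$ large, we may apply Lemma 2.2 to $S(-t')u(t')$ on $J'$.

We obtain a *frame* $(N,\xi,t_0,x_0)$, where $\xi$ is the left endpoint of the frequency interval in (2.3). It satisfies
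$$t_0\in J',\qquad N^2|J'|\ge\beta^2,\qquad\delta\log N\lesssim1,$$
with $\beta$ independent of $L$. Hence $N\to\infty$, $\delta\to0$ and $|I^*|\log N\to0$.

### 3.2. Euclidean limits

Use the symmetries to make $\xi=t_0=x_0=0$, and set $U_N(s,y)=N^{-1/2}u(s/N^2,y/N)$. The intervals $N^2I^*$ converge to a nondegenerate interval $I^\infty$, and $\int|U_N|^{6-\delta}=N^{\delta/2}L\lesssim L$.

We claim that $U_N$ is precompact in $L^2_{\rm loc}$. Its smooth truncation to frequencies $O(R)$ is bounded and equicontinuous, by the equation. For the remainder, apply Lemma 2.6 on intervals of length $O(N^{-2})$, with $\psi$ equal to $N^{-1}$ times a translated Fejér kernel of degree $N$. By (3.1), the squared local $L^2$ norm of the remainder is
$$O_L\Big(N^{-1}+\sum_{2^j\ge R}j^62^{-j/2}\Big).$$
This proves the claim.

Hence $U_N\to U$ in $L^5_{\rm loc}$, and in distributions in $y$ locally uniformly in $s$. The limit has mass at most $M$, and it lies in $L^6$ by Fatou's lemma. By the Euclidean Strichartz estimates it is a strong solution on $I^\infty\times\mathbb R$. We extend it globally.

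Let $\hat\varphi$ be compactly supported and of bounded variation, and let $\varphi_N=(2\pi)^{-1}N^{-1/2}\sum_k\hat\varphi(k/N)e^{ikx}$. If $t_N\in I^*$ and $N^2t_N\to s\in[-\infty,\infty]$, we claim that
$$(u(t_N),S(t_N)\varphi_N)_{L^2(\mathbb T)}\longrightarrow(e^{-is\partial_y^2}U(s),\varphi)_{L^2(\mathbb R)},\tag{3.2}$$
with the scattering state understood when $s$ is infinite. By approximation we may take $\hat\varphi$ smooth, and then the case of finite $s$ is clear.

Van der Corput's second derivative test gives
$$\|S(t)\varphi_N\|_\infty\lesssim N^{1/2}\big(|t|^{1/2}+(N^2|t|)^{-1/2}\big).\tag{3.3}$$
On $I^*\cap\{|t|\ge R/N^2\}$, (2.4) with $\lambda\sim(N/R)^{1/2}$ now yields $\int|S\varphi_N|^6\lesssim o(1)+R^{-1/4}$. Since $N^\delta\lesssim1$, Hölder's inequality shows that $\int|u|^5|S\varphi_N|$ over this set is asymptotically negligible as $R\to\infty$. Duhamel's formula gives (3.2).

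### 3.3. Counting the bubbles

Let $[s',s'']$ be the limit of $N^2J'$. By (2.3), and (3.2) with $\hat\varphi=1_{[0,1)}$, the free wave $\Psi=e^{i(s-s')\partial_y^2}U(s')$ has inner product of modulus $\gtrsim1$ with $e^{is\partial_y^2}\varphi$. The latter is bounded in $L^{6/5}$ for $|s|\le1$. Therefore $\|\Psi\|_{L^6([s',s'']\times\mathbb R)}\gtrsim1$, and the Strichartz estimates give
$$\|U\|_{L^6([s',s'']\times\mathbb R)}\gtrsim1,\qquad\|U\|_{L^\infty L^2}\gtrsim1,\tag{3.4}$$
independently of $L$.

Call two frames equivalent if all of the following stay bounded:
$$|\log(N/\tilde N)|,\quad|\xi-\tilde\xi|/N,\quad N^2|t_0-\tilde t_0|,\quad N\operatorname{dist}(\tilde x_0-x_0-2\xi(\tilde t_0-t_0),2\pi\mathbb Z).$$
Equivalent frames have the same limit up to a symmetry. The good intervals have disjoint interiors, so (3.4) and Dodson's bound allow only $O(1)$ of them in each class.

Choose one frame from each class. By (3.2) and (3.4), there is a normalized $\varphi$ with $\hat\varphi\in C_c^\infty$ whose associated wave has inner product of modulus $\gtrsim1$ with $u$ at time $\min I^*$. Waves from different classes are asymptotically orthogonal. For diverging scales or frequencies this is seen on the Fourier side. For diverging times it follows from (3.3), and for diverging positions from spatial decay. Bessel's inequality allows only $O(1)$ classes. Hence $L\lesssim1$, a contradiction. ∎

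**Corollary 3.1.** *Let $M$ be admissible and $0<\epsilon\le1$. If $|I|\le\tau(M,\epsilon)$, every solution of mass at most $M$ has $\|u\|_{Z(I)}\le\epsilon$ and $\|u\|_{X(I)}\lesssim_M1$.*

*Proof.* Theorem 1.1 gives $\delta^{1/6}\|u\|_{L^{6-\delta}(I)}\lesssim(\delta+|I|)^{1/6}$, which handles $\delta\le\delta_0(M,\epsilon)$. For $\delta\ge\delta_0$, use Hölder's inequality and the exponent $6-\delta_0/2$. Then apply Lemma 2.5. ∎

## 4. Estimates for Separated Frequencies

Put $\rho(k)=\log_2\log_2(2+|k|)$ and $w_{>y}=P_{\{\rho>y\}}w$, and define $w_{\le y}$ similarly. These projections are uniformly bounded on $Z$, by M. Riesz's theorem.

### 4.1. Distant frequencies

Suppose that $\|F\|_X\le1$ and that $F$ has spectrum in $[-N,N]$. Then $|F|\lesssim N^{1/2}$ and $\|F\|_{V^2(I;L^\infty)}\lesssim N^3$. Thus any product $G$ of at most five such functions, or of their moduli or conjugates, has
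$$\|G\|_{V^2(I;L^\infty)}\lesssim N^5.\tag{4.1}$$

**Lemma 4.1.** *If $N\ge2$ and $F,G$ have spectra in $|k|\le N$ and $|k|\ge N^{30}$ respectively, then*
$$\int_I|w_1w_2w_3w_4FG|\lesssim\|F\|_X\|G\|_X\prod_j\|w_j\|_Z.$$

*Proof.* Normalize the $X$ norms. Let $K_N$ be the Fejér kernel. Since $2K_{2N}-K_N$ reproduces $F$, we have $|F|^5\lesssim\psi:=|F|^5*(2K_{2N}+K_N)$. Lemmas 2.5 and 2.6, with (4.1), give
$$\int_I|F|^5|G|^2\lesssim\|F\|_5^5+N^6N^{-14}\lesssim1.$$
Interpolation with $\|G\|_{11/2}\lesssim1$ yields $\|FG\|_{55/17}\lesssim1$. Place each $w_j$ in $L^{110/19}$. ∎

### 4.2. A transversal iteration

The next proof alternates orthogonality with Hölder's inequality, as in Li's form [L] of Wooley's efficient congruencing. Du [Du, Lemma 4.1] uses a closely related iteration, which also stops on intervals of small mass. We need a version localized in time.

**Lemma 4.2.** *There are absolute constants $c,C_0>0$ with the following property. Let $0<h,\tau\le1$, $H\ge1$, $N^h\ge2^{40}$, $N\ge1/\tau$ and $\Lambda\ge\max(2,1/h,1/\tau)$. Let $f,g$ have unit $L^2$ norm and finite spectra in $|k|\le N$ and $|k|\ge N^{1+h/4}$ respectively. Suppose that*
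$$\frac1\tau\int_J\Xi_{\Lambda^{C_0}}(S\varphi/\|\varphi\|_2)\le H\tag{4.2}$$
*for all $|J|=\tau$ and all restrictions $\varphi$ of $f$ or $g$ to a frequency interval with $\|\varphi\|_2\ge\Lambda^{-C_0}$. Then, for $|J|=\tau$,*
$$\frac1\tau\int_J\big(\min(|Sf|,\Lambda)\min(|Sg|,\Lambda)\big)^{3+ch}\lesssim H.$$

*Proof.* Center $J$ at $0$. Choose a Schwartz function $\chi$ with $|\chi|\ge1$ on $[-1,1]$ and Fourier support in $[-1,1]$. Let $f^i=f$ for even $i$ and $f^i=g$ for odd $i$. Put $F^i=\chi(t/\tau)Sf^i$ and $\int^*=\tau^{-1}\int_{\mathbb R\times\mathbb T}$.

Choose powers of two $\ell_0\in[3N,6N)$ and $D\in(\frac14N^{1+h/4},\frac12N^{1+h/4}]$, and set $\ell_{i+1}=\max(1,\ell_i^2/D)$. We reach $\ell_i=1$ at an index $i_*$ with $2^{i_*}\lesssim1/h$. Let $\mathcal D_i$ be nested partitions of $\mathbb Z$ into intervals of $\ell_i$ integers, with $[-N,N]$ inside one member of $\mathcal D_0$. Put $\mathcal D_{-1}=\{\mathbb Z\}$.

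For $A\in\mathcal D_i$ put $m_A=\|P_Af^i\|_2^2$ and $\tilde F_A=m_A^{-1/2}P_AF^i$. Call $A$ *heavy* if $m_A\ge\Lambda^{-2C_0}$, and *light* otherwise.

Set $p_0=4+c'h$ and $p_{i+1}=8/(6-p_i)$. The quantity $(p_i-4)^{-1}+\frac12$ halves at each step. So $4<p_i\le5$ for $i\le i_*$ if $c'$ is small. For a small absolute $\epsilon$, let
$$B_i=\epsilon^{-i}\Lambda^3,\qquad\Theta_i(\zeta)=|\zeta|^2\min(|\zeta|^{p_i-2},B_i).$$
Choose $C_0$ so that $B_i\le\Lambda^{C_0/2}$ for $i\le i_*$. Define
$$\mathcal A_i=\sum_{A\in\mathcal D_i\text{ heavy}}\ \sum_{A''\in\mathcal D_{i-1}}m_A\sup_{z\in\mathbb R\times\mathbb T}\int^*\Theta_i(\tilde F_A)\,|P_{A''}F^{i+1}(\cdot+z)|^2 .$$

*Orthogonality.* Fix $\xi$ in the spectrum of $\tilde F_A$ and consider the lines $(t+s,x+2\xi s)$. Along them, the mode $k$ has frequency $\xi^2-(k-\xi)^2+O(1/\tau)$. The function $\Theta_i$ is uniformly comparable to a convex function. By Jensen's inequality, $\Theta_i(\tilde F_A)$ is dominated by its convolution along these lines with a positive kernel of bounded integral and bandwidth $O(\ell_i^2+1/\tau)=O(D\ell_{i+1})$.

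On the spectrum of $F^{i+1}$ we have $|k-\xi|\ge D$. Against the convolved weight, each $A'\in\mathcal D_{i+1}$ therefore interacts with only $O(1)$ others. The convolution is absorbed by the supremum over $z$. At the cost of an absolute constant, we may thus replace $|P_{A''}F^{i+1}|^2$ in $\mathcal A_i$ by $\sum_{A'\subset A''}|P_{A'}F^{i+1}|^2$.

*Light intervals.* Bound the cutoffs in this sum by a constant. For arbitrary translations, the sum of the squared free waves over all light $A'$ equals $O(1)+r$, where $\|r\|_{L^2(\mathbb T^2)}^2\lesssim\sum m_{A'}^2\le\Lambda^{-2C_0}$. This holds because $(k-k',k^2-k'^2)$ determines $k\ne k'$. By (4.2) and the $L^4$ Strichartz estimate, the light intervals contribute $O(H+B_i\tau^{-1}\Lambda^{-C_0})=O(H)$.

*Heavy intervals.* We use
$$\Theta_i(\zeta)|\zeta'|^2\le\epsilon^{-1}\Xi_{\Lambda^{C_0}}(\zeta)+\epsilon|\zeta|^2\Theta_{i+1}(\zeta').$$
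To check this, let $\sigma=\min(|\zeta|^{p_i-2},B_i)$. If $\sigma\le\epsilon|\zeta'|^{p_{i+1}-2}$, the second term suffices. Otherwise $\sigma|\zeta'|^2\le\epsilon^{-1}\sigma^{4/(p_i-2)}$, and the first term suffices. Apply the inequality to $\tilde F_A$ and the translated $\tilde F_{A'}$, and sum with weights $m_Am_{A'}$.

Altogether $\mathcal A_i\le C_\epsilon H+C\epsilon\mathcal A_{i+1}$. Also $\mathcal A_{i_*}\lesssim1$, since single modes are bounded. For small $\epsilon$ this gives $\mathcal A_0\lesssim H$, and so $\int_J\min(|Sf|,\Lambda)^{p_0}|Sg|^2\lesssim\tau H$. Interpolation with (4.2) for $g$ gives the claim with exponent $6p_0/(p_0+4)\ge3+ch$. ∎

### 4.3. The flux of mass

For integers $0\le y'<y$, the *ramp from $y'$ to $y$* is the multiplier $\phi$ equal to $0$ for $\rho\le y'$, equal to $1$ for $\rho\ge y$, and affine in $\rho$ in between.

**Proposition 4.3.** *For this ramp,*
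$$\Big|\operatorname{Im}\int_I|u|^4\bar w\,\phi(D)w\Big|\lesssim\frac y{y-y'}\|u\|_Z^4\|w\|_X^2 .$$

*Proof.* Normalize both norms and put $V=|u|^4$. The bilinear symbol is $\phi(k)-\phi(l)$. By averaging, it suffices to prove the bound $O(y)$ when $y'=y-1$.

The pairs with $|\lfloor\rho(k)\rfloor-\lfloor\rho(l)\rfloor|\ge8$ give $O(1)$ products to which Lemma 4.1 applies. For the remaining pairs we may restrict $w$ to $\rho<y+8$. Then $\|w\|_Y\lesssim2^y$.

Make a Whitney decomposition in $(\rho(k),\rho(l))$. At each dyadic scale $2^{-y}\le h\le1$ it consists of pairs of intervals of length $h$ at distance between $h$ and $7h$. There remain equal or adjacent pairs at the scale $2^{-y}$. On each pair, subtract a constant from $\phi$ so that it becomes $O(h)$. Each scale is then bounded by $O(1)$ expressions
$$h\int_IV\mathcal S,\qquad\mathcal S=\sum_\nu|F_\nu G_\nu|,$$
where $F_\nu,G_\nu$ are bounded multipliers of $w$ with boundedly overlapping spectra.

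Khintchine's inequality and Lemma 2.5 give $\|\mathcal S^{1/2}\|_Z\lesssim1$. Since $\log(2+\|\mathcal S\|_\infty)\lesssim2^y$, Hölder's inequality gives $\int_IV\mathcal S\lesssim2^y$. This handles the equal and adjacent pairs. For separated pairs it suffices to prove
$$\int_IV\mathcal S\lesssim y+1/h.\tag{4.3}$$

Let $\log\lambda_0=C(y+1/h)$ with $C$ large. Hölder's inequality bounds the contribution of $\{V\le\lambda_0^4\}$ by $O(\log\lambda_0)$. For $\lambda\ge\lambda_0$ put $V_\lambda=V1_{\{\lambda^2<V\le\lambda^4\}}$, so that $\int_IV_\lambda^{3/2}\lesssim\log\lambda$. We shall show that
$$\int_IV_\lambda\mathcal S\lesssim\lambda^{-c'h}\log\lambda.\tag{4.4}$$
Summation over $\lambda=\lambda_0^{2^j}$ then gives (4.3).

Let $q=3+ch\le10/3$ be the exponent of Lemma 4.2. For small $c'$ and all $s\ge0$,
$$V_\lambda s\le\lambda^{-c'h}(V_\lambda^{3/2}+s^q).\tag{4.5}$$
Each pair has spectra in $|k|\le N$ and $N^{1+h/2}-2\le|k|\le N^{256}$ for some $N$. Pairs with $N\le\lambda^{1/600}$ add only $O(\lambda^{1/2})$ to $\mathcal S$, which is acceptable. For the others, $N^h$ is large.

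Write $w=w^1+w^2+w^3$, cutting at the ranks $n_1=\lceil\lambda^{C_1}\rceil$ and $n_2=n_1^{100}$. Split $F=F_\nu$ and $G=G_\nu$ accordingly, writing $F^{12}=F^1+F^2$ and so on. Then
$$FG=(F^{12}G^{12}-F^2G^2)+F^{23}G^{23}+(F^1G^3+F^3G^1).$$

*The first group.* Split $I$ into $O(\log\lambda)$ intervals $J$ of length at most $\tau=1/\log n_2$ with $\|w^{12}\|_{Y(J)}\lesssim1$. By (2.2), Lemma 4.2 applies to free waves on these modes, with $\Lambda=n_2$ and $H\sim1/\tau$. By (Y1),
$$\|F^{12}G^{12}\|_{L^q(J)}\lesssim\|F^{12}\|_{Y(J)}\|G^{12}\|_{Y(J)},$$
and similarly for $F^2G^2$. Sum in $\nu$, apply (4.5), and sum in $J$.

*The second group.* Use (Y3) with $\tau=\lambda^{-20}$ to replace $w^{23}$ by a piecewise free wave, at cost $O(\lambda^{-5})$. On a cell $J$, let $f_\nu,g_\nu$ be the resulting data. There are $O(\lambda^2)$ pairs, so we may discard those in which either datum has norm below $\lambda^{-10}$.

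For the others, the normalized coefficients are $O(\lambda^{10}n_1^{-1/3})$. If $C_1$ is large, this forces $N\ge1/\tau$, and (2.4) gives (4.2) with $\Lambda=1/\tau$ and $H\sim\log\lambda$. Where one normalized wave exceeds $\Lambda$, their product is at most $\Lambda^{-4}$ times $\Xi_\Lambda$ of the larger one. Elsewhere use (4.5) and Lemma 4.2. We get
$$\int_JV_\lambda|Sf_\nu\,Sg_\nu|\lesssim\lambda^{-c'h}\Big(\tau\log\lambda+\int_JV_\lambda^{3/2}\Big)\|f_\nu\|_2\|g_\nu\|_2,$$
which sums to (4.4).

*The third group.* Let $\mathcal P=\sum_\nu|F^1_\nu|^2$ and $\mathcal R=\sum_\nu|G^3_\nu|^2$. We have $\int_I\mathcal P^3\lesssim\log\lambda$ and $\sum_a\sup_t|\widehat{\mathcal P^3}(t,a)|\lesssim n_1^6$. By (2.7), averaged over random signs in $\nu$,
$$\int_I|\hat{\mathcal R}(t,a)|\,dt\lesssim\lambda n_2^{-1/6}\qquad(a\ne0).$$
Hence $\int_I\mathcal P^3\mathcal R\lesssim\log\lambda$. Since $\|\mathcal R\|_{5/2}\lesssim1$, we obtain $\int_I(\mathcal P\mathcal R)^{5/3}\lesssim\log\lambda$. Apply (4.5) with $s=(\mathcal P\mathcal R)^{1/2}$. The term $F^3G^1$ is treated in the same way. ∎

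**Corollary 4.4.** *Let $u$ be a solution, of mass at most an admissible $M$, on each compact subinterval of $[t_0,T^*)$. If $T^*-t_0\le\tau(M)$, then*
$$\lim_{y\to\infty}\ \sup_{t_1<T^*}\|u_{>y}\|_{X([t_0,t_1])}=0.$$

*Proof.* By Corollary 3.1 we may assume that $\|u\|_Z\le\epsilon$. Let $x(y)$ be the supremum in the statement. It is finite and nonincreasing. For large $y$, $\mathcal N(u_{\le y-1})$ has no modes with $\rho>y$. Lemma 2.5 therefore gives
$$x(y)\lesssim\sup_t\|u_{>y}(t)\|_2+\epsilon^4x(y-1).$$
Let $\phi$ be the ramp from $y$ to $2y$, and put $w=u_{>y-8}$ and $F=u-w$. The increment of $\sum_k\phi(k)|\hat u(t,k)|^2$ is a constant multiple of
$$\operatorname{Im}\int\big(|u|^4w+(|u|^4-|F|^4)F\big)\overline{\phi(D)w}.$$
This is $O_M(\epsilon^3x(y-8)^2)$ by Proposition 4.3 and Lemma 4.1. For small $\epsilon$ we obtain $x(2y)\le C\|u_{>y}(t_0)\|_2+\frac12x(y-8)$. Let $y\to\infty$. ∎

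## 5. Proof of Theorems 1.2 and 1.3

### 5.1. The gauged nonlinearity

As in [B2], multiplication by $\exp(3i\mu\int_0^t\langle|u|^4\rangle)$ turns (NLS) into
$$\mathcal Lu=\mu\mathcal N^*(u),\qquad\mathcal N^*(u)=(|u|^4-3\langle|u|^4\rangle)u.$$
Its multilinear form $\mathcal N^*(u_1,\dots,u_5)$ is $u_1\bar u_2u_3\bar u_4u_5$ minus, for each odd $j$, the product of $u_j$ with the mean of the other four factors.

We seek $u=z+v$, where $z=S(t)\phi^\omega$ and $v(0)\in\mathcal E^\alpha$. Theorem 1.2 is the case $\phi=0$, and Theorem 1.3 is the case $v(0)=0$.

Given $n,N\ge2$, call a function of $X$ norm at most $1$ *sparse* if it has at most $n$ modes, and *low* if its spectrum lies in $[-N,N]$.

**Lemma 5.1.** *There is an absolute $c_1>0$ such that, for each $\phi\in L^2$, almost surely $z\in L^8(\mathbb T^2)$ and the following holds for all $I,n,N$. Let each $u_j$ be $z$, sparse or low. Let $g$ have finite spectrum, with $\|g\|_X\le1$ and $|\hat g|\le\eta\le1$. If there is a low input, assume that $g$ has spectrum in $|k|\ge N^{30^6}$. Then*
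$$\Big|\int_I\mathcal N^*(u_1,\dots,u_5)\bar g\Big|\lesssim_zn^5\eta^{c_1}.$$

*Proof.* Normalize $\|\phi\|_2\le1$ and put $c_k=\hat\phi(k)$. The $L^8$ bound is Khintchine's inequality. Let $z_l,g_l$ be the $l$-th modes of $z,g$.

*Step 1: removing the output mode.* Let $u_j^l=z-z_l$ if $u_j=z$, and let $u_j^l=u_j$ otherwise. Expand
$$\sum_l\int_Iu_1^l\bar u_2^lu_3^l\bar u_4^lu_5^l\,\bar g_l\tag{5.1}$$
in powers of $z_l$. The linear terms from odd positions are exactly the gauge terms belonging to $z$. Those from even positions are $O(\eta^{1/2})$, by Hausdorff–Young for the other four factors in $L^{4/3}$ and the bound $\|\hat g(t)\|_{\ell^4}\le\eta^{1/2}$. Higher terms are $O(\eta)$, and the other gauge terms are $O(n\eta)$. It therefore suffices to bound (5.1).

*Step 2: separating the inputs.* If there is a low input, split each $z$ at the frequencies $N^{30^j}$, $0\le j\le6$. Each resulting product has some $N_*=N^{30^j}$, $j\le5$, such that every piece lies in $|k|\le N_*$ or in $|k|>N_*^{30}$. Let $G$ be the product of the pieces of the first kind and the low inputs. It has at most four factors, or else the integral vanishes. If there is no low input, put $G=N_*=1$.

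By inclusion–exclusion and induction, the remaining product of pieces of $z-z_l$ is a bounded combination of products of diagonal sums with one sum over pairwise distinct indices. A diagonal sum has at least two factors with the same index, so its coefficients are summable. Expand the diagonal sums and the sparse inputs into modes. The condition that a diagonal index differs from $l$ merely deletes a mode of $g$. At total cost $O(n^5)$, we are left with
$$\int_Ie\,\varphi\,G\,\Phi(g),\qquad\Phi(g)=\sum_l\Pi^l\bar g_l.\tag{5.2}$$
Here $e$ is a character of $\mathbb T^2$ and $\|\varphi(t)\|_{V^2}\le1$. The function $\Pi$ is a product of $d\le5$ pieces of $z$ or $\bar z$, summed over distinct indices only, and $\Pi^l$ omits the index $l$.

Rank the indices by $|c_k|$. For dyadic $m$, let $\Pi_{\le m}$ use only ranks at most $m$, and put $\Pi_m=\Pi_{\le2m}-\Pi_{\le m}$. We estimate (5.2) with $\Pi$ replaced by either of these.

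Put $\theta=1/100$ and $\Omega=N_*^{30}m^\theta$. For frequencies $k$ of $g$, or of a factor of $\Pi$,
$$\text{each interval of length }O(\Omega)\text{ contains }k^2\text{ for only }O(m^\theta)\text{ values of }k.\tag{5.3}$$

*Step 3: localization in time frequency.* Let $\Pi^\sharp=(\sum_l|\Pi-\Pi^l|^2)^{1/2}$, so that $|\Phi(g)|\le|\Pi||g|+\Pi^\sharp\|g(t)\|_2$. Both $\Pi$ and $\Pi^\sharp$ have bounded second moments at each point. For given $m$ there are only $m^{O(1)}$ different choices of the pieces. Hypercontractivity and Borel–Cantelli therefore give, almost surely, $\|\Pi\|_{12}+\|\Pi^\sharp\|_{12}\lesssim m^\epsilon$ for all $m$ and all choices. Here $\epsilon$ is any small fixed number. Consequently
$$\|\Phi(g)\|_{7/2}\lesssim m^\epsilon\|g\|_X,\qquad\|\Phi(g)\|_1\lesssim m^\epsilon\|g\|_{L^2_{t,x}}.\tag{5.4}$$

Only $O(N_*m^5)$ modes of $g$ contribute to (5.2). We discard the others, so that $\|g\|_Y\lesssim\log(2N_*m)$. Extend $g$ and $\varphi G$ by zero to $\mathbb T^2$.

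The function $\varphi G$ is bounded in $L^{1.45}$. Retracting its values onto the disc of radius $m^{\theta/10}$ changes it by $O(m^{-c})$ in $L^{7/5}$. Next convolve in time with the Fejér kernel of degree $\Omega$. By (4.1) and (2.5), this changes it by $O(m^{-\theta/2})$ in $L^2$. By (5.4), we may replace $\varphi G$ by the result $G_1$ with error $O(m^{-c})$.

Consider the $l$ of rank greater than $2m$ for which $-l^2$ is at distance more than $2\Omega$ from every time frequency of $e\Pi$. For these $l$, only time frequencies of $S(-t)g$ beyond $\Omega$ contribute. By (2.5), their total contribution is
$$O(m^{\theta/10+\epsilon}\Omega^{-1/2}\|g\|_Y)=O(m^{-c}).$$
By (5.3), only $O(m^{5+\theta})$ modes remain. Thus (5.2) for $\Pi_{\le m}$ is $O(m^{-c}+m^7\eta)$.

*Step 4: a random matrix.* For $\Pi_m$, expand the remaining part of $g$ as $\sum_je^{ijt}S(t)f_j$, with $\|f_j\|_2\lesssim1$. Its $Y$ norm is now $O(\log2m)$. By (2.5) and (5.4), the terms with $|j|>m^\theta$ contribute $O(m^{-c})$. Every other term is $O(m^{\theta/10}\|T\|)$. Here $T$ sends $\overline{\hat f}$ to those Fourier coefficients of $\Phi(Sf)$ whose time frequency lies in an interval $\mathcal J$ of length $2\Omega$.

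We claim that, almost surely, $\|T\|\lesssim m^{-1/5}$ for all choices of the parameters. The argument is in the spirit of the random tensor estimates of [DNY].

Put $\gamma(k)=(k,-k^2)$. The matrix $T$ is a chaos $\sum\omega_{k_1}\cdots\omega_{k_d}T_{\mathbf k}$ over distinct indices. The entry $(p,l)$ of $T_{\mathbf k}$ has modulus at most $\prod_j|c_{k_j}|$, and it vanishes unless
$$p=\sum_j\pm\gamma(k_j)-\gamma(l)\in\mathbb Z\times\mathcal J,\qquad l\notin\{k_1,\dots,k_d\}.$$
Decoupling [dP] and the iterated noncommutative Khintchine inequality [P, §9.8] give
$$\mathbb E\operatorname{tr}(T^*T)^2\lesssim\max_\Sigma\operatorname{tr}(T_\Sigma^*T_\Sigma)^2\le\max_\Sigma\|T_\Sigma\|^2\|T_\Sigma\|_{HS}^2.$$
Here $\Sigma\subset\{1,\dots,d\}$, and $T_\Sigma$ is the deterministic matrix of coefficients with rows $(p,k_\Sigma)$ and columns $(l,k_{\Sigma^c})$. By (5.3), $\|T_\Sigma\|_{HS}^2\lesssim m^\theta$.

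After splitting into $d$ terms and relabeling, we may assume that $|c_{k_1}|^2\le1/m$. The matrix $T_\Sigma$ is block diagonal according to the value of $\sum_{j\notin\Sigma}\pm\gamma(k_j)-\gamma(l)$. Each block is dominated by the rank-one matrix $\prod_{j\in\Sigma}|c_{k_j}|\prod_{j\notin\Sigma}|c_{k_j}|$, restricted to its rows and columns. There are two cases.

* If $1\in\Sigma$, the other indices in $\Sigma$ leave $O(m^\theta)$ choices of $k_1$, by (5.3).
* If $1\notin\Sigma$, the other indices in $\Sigma^c$ fix $\pm\gamma(k_1)-\gamma(l)$. This leaves at most two choices, because $k_1\ne l$.

So $\|T_\Sigma\|^2\lesssim m^{\theta-1}$, and $\mathbb E\operatorname{tr}(T^*T)^2\lesssim m^{2\theta-1}$.

To make this uniform in the parameters, note that every entry of $T^*T$ is, up to conjugation, of the form
$$\sum_{p\in\mathbb Z\times\mathcal J'}\widehat{\Pi^l}(p)\overline{\widehat{\Pi^{l'}}(p+p')}$$
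with $\mathcal J'$ an interval. For given $m$, there are only $m^{O(1)}$ different polynomials in the signs of this form, each of degree at most $10$. Almost surely, each is bounded by $O(m^\epsilon)$ times its $L^2(d\omega)$ norm. Summing squares gives $\|T\|^4\lesssim m^{2\epsilon+2\theta-1}$, which proves the claim.

Thus $\Pi_m$ contributes $O(m^{-c})$. To conclude, write $\Pi=\Pi_{\le m_0}+\sum_{m\ge m_0}\Pi_m$ with $m_0\sim\eta^{-1/14}$. ∎

Fix such a $z$ from now on. Constants may depend on $z$ and on $\alpha\ge1/4$.

### 5.2. Local well-posedness

For $a\in\ell^2$, let $e_n(a)$ be its $\ell^2$ norm after deletion of its $n$ largest entries. Put
$$\mathcal K_n(a)=\sup\Big\{\sum_k|a_kb_k|:\|b\|_2\le1,\ \|b\|_\infty\le1/n\Big\},\qquad\|a\|_\alpha^2=\sum_{i\ge0}4^{\alpha i}\mathcal K_{2^{2^i}}(a)^2.$$
We have $e_{n^2}(a)\le\mathcal K_n(a)\le e_n(a)+n^{-1/2}\|a\|_2$. Hence $\|a\|_\alpha^2\sim\sum_n\log^{2\alpha}(n+2)\,(a_n^*)^2$, where $a^*$ is the decreasing rearrangement.

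Since $a_n^*\lesssim n^{-1/2}$, and terms with $a_n^*\le1/n$ are harmless, $\|\hat f\|_\alpha$ is finite exactly for $f\in\mathcal E^\alpha$. We take it as the norm of $\mathcal E^\alpha$, and define $\|w\|_{Y^\alpha(I)}=\|(a_k(w))\|_\alpha$.

Cutting at the ranks $2^{2^j}$ gives $w=\sum_jw^j$ with $\sum_j4^{\alpha j}\|w^j\|_Y^2\sim\|w\|_{Y^\alpha}^2$. By (2.2), $Y^\alpha\subset L^6\cap C(I;\mathcal E^\alpha)$. Apply (2.9) with the block of smallest index as $g$. Since $4\alpha\ge1$, we obtain
$$\int_I|w_1w_2w_3w_4fg|\lesssim\|f\|_Y\|g\|_Y\sum_{j_1,\dots,j_4}2^{\min j_i}\prod_i\|w_i^{j_i}\|_Y\lesssim\|f\|_Y\|g\|_Y\prod_i\|w_i\|_{Y^\alpha}.\tag{5.5}$$
If one factor is $z$, we use instead
$$\int_I|w_0w_1\cdots w_5|\lesssim\|w_0\|_{L^8(I)}\prod_{i=1}^5\|w_i\|_Z.\tag{5.6}$$
Gauge terms are bounded in $L^1L^2$ by the $L^4$ Strichartz estimate.

**Lemma 5.2.** *For each $A$ there is $\epsilon_A>0$ with the following property. Suppose that $\|v_0\|_{\mathcal E^\alpha}\le A$, and that deleting $n_0$ modes leaves norm at most $\epsilon_A$. Then*
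$$\mathcal Lv=\mu\mathcal N^*(z+v),\qquad v(t_0)=v_0,$$
*has a solution in $Y^\alpha$ for a time depending only on $z,A,n_0$. It depends on $v_0$ in a locally Lipschitz way, and solutions in $Y^\alpha$ are unique.*

*Proof.* Consider the Duhamel integral of $\mathcal N^*(u_1,\dots,u_5)$, where each input is $z$ or lies in the unit ball of $Y^\alpha$. By (Y2), $\mathcal K_n$ of its sequence $(a_k)$ is controlled by testing against $g$ with $\|g\|_Y\le1$ and $|\hat g|\le1/n$.

Split each $Y^\alpha$ input into its first $\lceil n^{c_1/10}\rceil$ modes and a remainder. Terms without a remainder are $O(n^{-c_1/2})$ by Lemma 5.1. The others are bounded by the $Y$ norm of a remainder, by (5.5) and (5.6). Summing over $n=2^{2^i}$ shows that the Duhamel integral is bounded in $Y^\alpha$.

Now write $v=v^\flat+v^\sharp$, where $v^\flat$ is the free evolution of the $n_0$ modes. Terms with at least two factors $v^\sharp$ have small Lipschitz constant on a ball of radius $O(\epsilon_A)$. In the other terms, four inputs come from $z$ and $v^\flat$. The $L^8(I)$ norms of $z$, and of all projections of $v^\flat$, tend to $0$ with $|I|$, uniformly in $t_0$. By (5.6), the remainder terms above gain a factor $o(1)$, and the other terms are bounded by $\min(o(1),Cn^{-c_1/2})$. So the Duhamel map is a contraction for small $|I|$.

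For uniqueness, write each of two solutions as finitely many modes plus a part small in $Y^\alpha$. On short intervals, (5.5) and (5.6) give $\|v-v'\|_Y\le\frac12\|v-v'\|_Y$. ∎

### 5.3. Proof of global well-posedness

Let $u=z+v$ have admissible mass $M$, and suppose that its maximal time $T^*$ is finite. Let $\epsilon$ be small. By Corollary 3.1, choose $t_0<T^*$ so that, on every $I=[t_0,t_1]\subset[t_0,T^*)$,
$$\|u\|_Z+\|v\|_Z+\|z\|_{L^8}\le\epsilon,\qquad\|v\|_X\lesssim1.$$
The gauge factor has bounded variation and $\|z_{>y}\|_Y\to0$, so the conclusion of Corollary 4.4 holds for $v$. Implicit constants below do not depend on $\epsilon$, on $t_1$, or on the parameters $n_0,y_0$ which we now introduce.

For large integers $n_0,y_0$, and an absolute integer $R\ge\max(2^{40},21/c_1)$, set
$$n_i=n_0^{R^i},\qquad r_i=\log n_i,\qquad y_{i+1}=y_i+40+\lfloor2^{-i}y_i\rfloor.$$
Then $y_i\le C(y_0)+40i$ and $y_{i+1}/(y_{i+1}-y_i)\lesssim2^i$.

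Let $E_i$ consist of the first $n_i$ modes of $v$ on $I$, together with the $n_i$ largest modes of $v(t_0)$. Put
$$\Gamma_i=\{\rho\le y_i\}\cup E_i,\qquad x_i=\|P_{\Gamma_i^c}v\|_X,\qquad d_i=\|P_{\Gamma_i^c}v\|_{L^\infty L^2},$$
$$b_i=\min\big(\|v_{>y_0}(t_0)\|_2,\ e_{n_i}(\hat v(t_0))\big).$$
Also put $E_{-1}=\emptyset$ and $x_{-1}=\|v_{>y_0}\|_X$. The $x_i$ are nonincreasing, and we take $y_0$ so large that $x_{-1}\le\epsilon$.

Fix $i\ge0$ and write $u=U+w$, where
$$U=z+F+f,\qquad F=v_{\le y_i},\qquad f=P_{E_i}v_{>y_i},\qquad w=P_{\Gamma_i^c}v.$$
Suppose that $g$ has spectrum in $\Gamma_{i+1}^c$, with $\|g\|_X\lesssim1$ and $a_k(g)\le a_k(v)$. Then $|\hat g|\lesssim n_{i+1}^{-1/3}$. On any subinterval of $I$, Lemma 5.1 gives
$$\Big|\int\mathcal N^*(U)\bar g\Big|\lesssim n_i^{-2}.\tag{5.7}$$
Infinite spectra are allowed here, since truncations of $g$ converge in $Y^\alpha\subset L^6$.

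*Step 1: the $X$ norm.* The difference $\mathcal N^*(u)-\mathcal N^*(U)$ is the sum of $\mathcal N(u)-\mathcal N(U)$ and gauge terms of size $O(\epsilon^3x_i)$ in $L^1L^2$. For $n\ge3$, apply Lemma 2.5(b) to $\mathcal N(u)-\mathcal N(U)$. On a resulting interval $J$, let $B=\|P_Ev\|_{Y(J)}$, where $E\subset\Gamma_{i+1}^c$ and $|E|\le n$. By (Y2) and (5.7),
$$B^2\lesssim d_{i+1}B+(1+B)n_i^{-2}+\epsilon^3x_iB.$$
Hence
$$x_{i+1}\lesssim d_{i+1}+n_i^{-1}+\epsilon^3x_i.\tag{5.8}$$

*Step 2: the mass.* Let $\psi$ be the ramp from $y_{i+1}$ to $y_{i+2}$, and put
$$g=\psi(D)P_{E_{i+1}^c}v=\psi(D)w-\psi(D)P_{E_{i+1}}w.$$
The increment of $\sum_{k\notin E_{i+1}}\psi(k)|\hat v(t,k)|^2$ is a constant multiple of $\operatorname{Im}\int\mathcal N^*(u)\bar g$. We have already bounded $\mathcal N^*(U)$ and the gauge terms. What remains is $\mathcal N(w)$ and an error of size $O(|U|^4|w|+|U||w|^4)$.

Proposition 4.3 and (2.9) give
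$$\Big|\operatorname{Im}\int\mathcal N(w)\bar g\Big|\lesssim(2^i+r_{i+1})x_i^6\lesssim r_{i+1}x_i^6.$$
In the error, replace $U$ in turn by $z$, $F$ and $f$. The first two contribute $O(\epsilon^3x_i^2)$, by (5.6) and Lemma 4.1 respectively.

For the third, write $f=\sum_{j=0}^iP_{E_j\setminus E_{j-1}}f$. The $j$-th term has at most $2n_j$ modes and $X$ norm at most $x_{j-1}$. By (2.9) and Hardy's inequality, $f$ contributes at most a constant times
$$x_i^2\sum_{j=0}^ir_j\Big(\sum_{j'=j}^ix_{j'-1}\Big)^4\lesssim\sigma_ix_i^2,\qquad\sigma_i:=\sum_{j=0}^{i+1}r_jx_{j-1}^4.$$
Thus $d_{i+2}^2\lesssim b_i^2+n_i^{-2}+(\epsilon^3+\sigma_i)x_i^2$. Together with (5.8), this gives
$$x_{i+2}\le C(b_i+n_i^{-1})+C(\epsilon+\sigma_i^{1/2})x_i.\tag{5.9}$$

*Step 3: induction.* Fix $\epsilon$ with $4C\epsilon\le R^{-2\alpha}$. Define numbers independent of $t_1$ by
$$\bar x_{-1}=\bar x_0=\bar x_1=\sup_{t_1<T^*}x_{-1},\qquad\bar x_{i+2}=C(b_i+n_i^{-1})+\tfrac12R^{-2\alpha}\bar x_i.$$
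Since $v(t_0)\in\mathcal E^\alpha$, dominated convergence and Corollary 4.4 give $\|R^{\alpha i}\bar x_i\|_{\ell^2}\lesssim n_0^{-1}+o(1)$ as $y_0\to\infty$. As $\alpha\ge1/4$,
$$\sum_jr_j\bar x_{j-1}^4\lesssim(\log n_0)(n_0^{-1}+o(1))^4.$$
Choose $n_0$, and then $y_0$, so that the left side is at most $\epsilon^2$. Induction in (5.9) now gives $x_i\le\bar x_i$ for all $i$.

Finally, $\log|\Gamma_i|\le C(n_0,y_0)R^i$. So, for every $t\in[t_0,T^*)$, deleting $\exp(C(n_0,y_0)R^i)$ modes from $v(t)$ leaves $L^2$ norm at most $\bar x_i$. Since $\sum_iR^{2\alpha i}\bar x_i^2<\infty$, the functions $v(t)$ satisfy the hypotheses of Lemma 5.2 uniformly. This contradicts the maximality of $T^*$. Negative times follow by time reversal.

Iterating Lemma 5.2 along a compact piece of the orbit gives Lipschitz dependence on $[-T,T]$. The gauge transformation and its inverse are Lipschitz on bounded subsets of $Y^\alpha$. This proves Theorem 1.2 and the existence statement of Theorem 1.3. ∎

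### 5.4. Stability in $L^2$

Return to the ungauged equation. In both cases of Theorem 1.3, $|u|\le|z|+|v|$ with $v$ locally in $Y^\alpha$ for some $\alpha>1$. Thus $\sum_j2^j\|v^j\|_Y<\infty$.

By Corollary 3.1, we may work on intervals on which $\|u\|_Z+\|u'\|_Z\le\epsilon$. Put $w=u'-u$ and $b=\|w\|_{L^\infty L^2}$. Lemma 2.5 gives $\|w\|_Z\lesssim b+\epsilon^4\|w\|_Z$, so $\|w\|_Z\lesssim b$. Moreover,
$$\operatorname{Im}\big((\mathcal N(u')-\mathcal N(u))\bar w\big)=(|u'|^4-|u|^4)\operatorname{Im}(u\bar w).$$
Use (5.6) for $z$ and (2.9) for each block of $v$. If $t_0$ is an endpoint of the interval, then
$$b^2\le\|w(t_0)\|_2^2+C\int|u|(|u|+|u'|)^3|w|^2\le\|w(t_0)\|_2^2+C(u,T)\epsilon^3b^2.$$
Choose $\epsilon$ small and iterate. This proves (1.1). ∎

## Appendix A. Level Sets of Waves with Small Coefficients

We prove Proposition 2.1 by a high–low argument [GMW]. Partitions into arcs of equal mass appear in [CDW], and the stopping argument in Step 1 is close to that of Du [Du, Lemma 5.1]. We may assume that $b=1$ and that $f$ has finite spectrum. Put $\tau=|I|$.

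*Step 1: two separated pieces.* Let $F_1,F_2$ be the restrictions of $Sf$ to intervals $A_1,A_2$ at distance $D\ge\operatorname{diam}A_1$. Let $\mathcal O$ be the part of $I\times\mathbb T$ where $|F_1|,|F_2|>\lambda$. We claim that
$$\lambda^6|\mathcal O|\lesssim\tau+(\lambda\eta)^{1/2}.\tag{A.1}$$
We may take $\lambda$ large. By (2.1), and by enlarging $I$, we may assume that $\lambda\eta\le\tau^2$. By symmetry, take $A_1\subset[-2D,-D]$ and $A_2\subset[0,\infty)$.

For a small constant $c$, divide $A_1\cup A_2$ into at most $c\lambda^2$ intervals $B$ with $\|P_Bf\|_2^2\lesssim\lambda^{-2}$. Put $F_B=SP_Bf$. Write $g=\sum_B|F_B|^2=g_0+h$, where $g_0\le1$ is the mean.

At spatial frequency $a\ne0$, the time frequencies of $h$ are $2|a|$-separated, and the squared coefficients sum to at most $\eta^2$. Over all $a$ they sum to $O(\lambda^{-2})$. The mean value theorem for separated frequencies gives, for every $|J|=\tau$,
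$$\int_J|h|^2\lesssim\tau\lambda^{-2}+\eta^2/\tau\lesssim\tau\lambda^{-2}.\tag{A.2}$$

Lift to $\mathbb R^2$ and use the coordinates $\zeta=(x,Dt)$. The two frequency arcs have slopes in $[2,4]$ and $(-\infty,0]$, so they are uniformly transversal. Let $\kappa\sim(1+|\zeta|)^{-10}$ be a probability density with Fourier support in the unit ball, and put $\kappa_r=r^{-2}\kappa(\cdot/r)$.

The function $h*\kappa_{D\tau}$ has $O(\tau^{-2})$ terms, each of size at most $\eta^2$. So $g*\kappa_{D\tau}<2$. On $\mathcal O$, Cauchy–Schwarz gives $g\ge1/c>2$. Each $\zeta\in\mathcal O$ therefore has a radius $r<D\tau$ with $g*\kappa_r(\zeta)=2$.

Consider the ball $\mathcal B=B(\zeta,5r)$. If the space-time spectrum of $F_B$ has diameter at most $1/r$, then $|F_B|^2\lesssim|F_B|^2*\kappa_r(\zeta)$ on $\mathcal B$. These blocks sum to at most $C\sqrt c\,\lambda\le\lambda/2$.

Let $H_1,H_2$ be the sums of the other blocks in $A_1,A_2$. Let $\psi$ be a Schwartz bump adapted to $\mathcal B$, with bandwidth $1/r$. The $1/r$-neighborhoods of the arcs of these blocks have bounded overlap, so $\|\psi H_j\|_2^2\lesssim r^2$. Transversality and Plancherel's theorem give
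$$\|\psi H_1\,\psi H_2\|_2^2\lesssim r^{-2}\|\psi H_1\|_2^2\|\psi H_2\|_2^2\lesssim r^2.$$
Hence $|\mathcal O\cap\mathcal B|\lesssim\lambda^{-4}r^2$.

Let $\varpi(t)=(1+\operatorname{dist}(t,I)/\tau)^{-1}$. Since $|h|*\kappa_r(\zeta)\ge1$ and $r\le D\tau$, the Hardy–Littlewood maximal function of $\varpi h$ is $\gtrsim1$ on $B(\zeta,r)$. Vitali's lemma, the maximal theorem and (A.2) now give, per spatial period,
$$|\mathcal O|\lesssim\lambda^{-4}\int_{\mathbb R\times\mathbb T}\varpi^2|h|^2\lesssim\tau\lambda^{-6}.$$

*Step 2: broad and narrow points.* Let $\mathcal C<\infty$ be the best constant in the proposition for functions with a bounded number of modes, and let $K$ be large. By (2.1) and the trivial bound, we may assume that $\lambda\ge1$ and $\lambda\eta\le1/K$. Divide the spectrum into at most $K+1$ intervals, each carrying squared $L^2$ norm $O(1/K)$.

Where $|Sf|>\lambda$, either one piece exceeds $\lambda/8$, or at least four pieces exceed $\lambda/(2K+2)$. Among four ordered intervals, the shorter of the two middle ones is separated from an outer one by at least its own diameter. So (A.1) applies in the second case. Therefore
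$$\mathcal C\le C_K+CK\cdot K^{-5/2}\,\mathcal C.$$
For large $K$ this bounds $\mathcal C$ independently of the number of modes. ∎
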